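# Genus thirty K3 surfaces and secant spaces of the Fano threefold $V_{22}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** A prime Fano threefold of genus twelve spans a $\mathbb P^{13}$. We study its four-secant spaces through a general point and prove that they are parametrized by a K3 surface of genus $30$. The threefold and the point can be recovered from two rigid vector bundles on this surface. It follows that a general polarized K3 surface of genus $30$ has a unique model of this kind, and that the moduli space of these surfaces is rational. The universal surface is rational too.

## 1. Introduction

Let $\mathcal F_g$ be the moduli space of primitively polarized K3 surfaces $(S,h)$ with $h^2=2g-2$. It is irreducible of dimension $19$. We work over $\mathbb C$, except in Section 4 where a function field is also used.

Mukai's models show that $\mathcal F_g$ is unirational for $g\le 13$ and $g=16,18,20$. He also announced the case $g=17$ (see the survey in [HS, §7]). Genus $14$ is due to Nuer [Nue], genus $22$ to Farkas and Verra [FV], and genus $33$ is the subject of [Kar]. Recently Meng added genera $21$ and $15$ [Men1, Men2]. On the other hand $\mathcal F_g$ is of general type for $g\ge 63$ [GHS]. To our knowledge the unirationality of $\mathcal F_{30}$ was open. We prove that it is rational, starting from the following threefold.

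**Theorem** ([Muk92a]; see [Sch01, KPS]). *Let $V$ be a vector space of dimension $7$ and $N\subset\wedge^2V^\vee$ a general net of skew forms. Let $X\subset G(3,V)$ be the variety of subspaces isotropic for $N$, and $L$ its Plücker line bundle.*

- *$X$ is a smooth threefold with $\operatorname{Pic}X=\mathbb ZL$, $K_X=-L$ and $L^3=22$.*
- *$M:=H^0(L)^\vee$ is the $14$-dimensional space of trivectors in $\wedge^3V$ killed by contraction with $N$.*
- *$PGL(V)$ acts generically freely on nets, and the quotient is birational to the moduli space $\mathcal M_3$ of curves of genus $3$.*

**Definition 1.0.1.** For a finite subscheme $Z\subset X$ let $\langle Z\rangle\subset M$ be its linear span. For $\mu\in M$ put
$$S_\mu=\{Z\in \operatorname{Hilb}^4(X)\ :\ \mu\in\langle Z\rangle\}.$$

This is an analogue of the varieties of sums of powers, used by Mukai in genus $20$ [Muk92b] and by Iliev and Ranestad for cubic fourfolds [IR]. See [GRV] for apolar subschemes of other varieties.

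Section 2 studies $S_\mu$ with the rank two Mukai bundle of $X$. A skew form on its sections plays the part of the catalecticant in [Muk92b]. Section 3 contains the linear algebra of four planes in $\mathbb P^6$. We use it in Section 4 to find the degree of $S_\mu$, and obtain the following

**Theorem** (Th. 2.4.1, Th. 4.3.1). *For general $(N,\mu)$, $S_\mu$ is a smooth K3 surface with a natural primitive polarization $h$ of degree $58$.*

In Section 5 we recover $(X,[\mu])$ from $(S_\mu,h)$ and deduce the main result.

**Theorem** (Th. 5.1.1, Cor. 5.1.2). *The map $(N,[\mu])\mapsto (S_\mu,h)$ is birational from the space of such pairs modulo $PGL(V)$ to $\mathcal F_{30}$. The space $\mathcal F_{30}$ and the universal surface $\mathcal F_{30,1}$ are rational.*

No computer calculation is used.

## 2. The surface of four-secant spaces

### 2.1. The Mukai bundle and small subschemes of $X$

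Let $U$ be the tautological subbundle on $X$; it has no sections. We need the following known facts.

- $X\subset\mathbb P(M)$ is arithmetically Cohen–Macaulay and cut out by quadrics, and $c_2(T_X)\cdot L=24$ [IP]. Its lines form a curve and its conics form a surface [KPS].
- $X$ has a simple, globally generated bundle $G$ of rank $2$ with $\det G=L$, $c_2(G)\cdot L=7$, $h^0(G)=8$ and $H^\bullet(G^\vee)=0$ (Mukai; see [BKM]). We put $H=H^0(G)$.
- If a plane meets $X$ in a finite scheme, this scheme has length at most $3$.

The last point holds for every scheme with property $N_2$ [EGHP, Th. 1.1]. Now a very general hyperplane section of $X$ has Picard group $\mathbb ZL$, so a general curve section has Clifford index $5$ [Laz]. This curve satisfies $N_2$ [Sch91, Voi], and hence so does $X$.

**Lemma 2.1.1.** *Let $\mathcal A$ be $G$ or $U^\vee$, and $r$ its rank. The wedge product of $r$ independent sections of $\mathcal A$ is nonzero. If $H'\subset H$ has dimension $b\geq 2$, the image of $\wedge^2H'$ in $H^0(L)$ has dimension at least $2b-3$.*

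*Proof.* If the product vanishes, the sections generically generate a saturated subsheaf $\mathcal A'$ of rank $<r$. The quotient is globally generated and has no nonzero map to $\mathcal O_X$, so its first Chern class is at least $L$. Hence $c_1(\mathcal A')\le0$ and $\mathcal A'$ is trivial, which contradicts $h^0(\mathcal A')\ge r$. Thus $\wedge^2H'\to H^0(L)$ induces a finite morphism on $G(2,H')$, and this gives the bound. ∎

**Lemma 2.1.2.** *Let $Z\subset X$ be a scheme of length $4$ which does not span a $\mathbb P^3$. There are a line or conic $C\subset X$ and a subscheme $Z'\subset Z\cap C$, of length at least $3$, such that every subscheme of colength one in $Z'$ has the same span as $C$.*

*In particular the plane spanned by three general points of $X$ contains no other point of $X$.*

*Proof.* If $Z$ has a collinear subscheme $Z'$ of length $3$, its line lies in $X$ and we take it for $C$. Otherwise all subschemes of length $3$ span the same plane $\Pi$. The scheme $\Pi\cap X$ is cut out by conics, and is neither finite nor equal to $\Pi$. If it were a line with at most one residual point, $Z$ would meet this line in length at least $3$. So it is a conic, and we take $Z'=Z$.

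The last assertion follows because two general points of $X$ lie on no line or conic. ∎

**Lemma 2.1.3.**

i) *The sections of $G$ vanishing at three general points form a pencil with finitely many common zeros.*

ii) *The quadruples of points at which some nonzero section of $G$ vanishes form an irreducible divisor $D\subset X^4$. For a general quadruple of $D$, no hyperplane section of $X$ is singular at all four points.*

*Proof.* The zero scheme $C$ of a section $s\ne0$ is a curve of degree $7$, since $H^0(G\otimes L^{-1})=0$. The Koszul complex gives
$$H^1(\mathcal I_C)=0,\qquad H^0(\mathcal I_C\otimes L)=s\wedge H,\qquad H^0(\mathcal I_C\otimes G)=\mathbb Cs. \tag{1}$$
For general $s$ the curve $C$ is therefore smooth and irreducible. So
$$J_m=\{([s],p_1,\dots,p_m)\ :\ s(p_1)=\dots=s(p_m)=0\}$$
has dimension $7+m$, and its only component of this dimension is the one dominating $\mathbb P(H)$.

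The fibres of $J_3\to X^3$ are linear spaces of positive dimension. Hence the general one is a pencil whose general member has an irreducible zero scheme. Then i) follows from (1).

The image $D$ of $J_4$ has dimension at most $11$ and is defined by an $8\times 8$ determinant. So it is an irreducible divisor. At a general point of $D$ the section $s$ is unique up to a scalar, and the $p_i$ are distinct points of a smooth irreducible $C$.

Let $\ell\in H^0(L)$ be singular at these points. It has at least $8$ zeros on $C$, so it vanishes on $C$ and $\ell=s\wedge t$. As $ds$ is surjective at $p_i$, we get $t(p_i)=0$ for all $i$. Hence $t\in\mathbb Cs$ and $\ell=0$. ∎

### 2.2. Sums of four points

Let $\hat X\subset M$ be the affine cone over $X$; it is normal. For a nonzero $\nu_i\in\hat X$ we write $p_i\in X$ for the corresponding point. To $\mu\in M$ we attach the skew form $\sigma_\mu(s,t)=\mu(s\wedge t)$ on $H$.

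If $\mu=\nu_1+\dots+\nu_4$, then $\sigma_\mu$ is nondegenerate exactly when all $\nu_i\neq0$ and $(p_i)\notin D$. In that case $H=\bigoplus G_{p_i}$ is an orthogonal decomposition, and the $\nu_i$ are linearly independent.

**Lemma 2.2.1.** *Assume that $\mu=\sum\nu_i$ and that $\sigma_\mu$ is nondegenerate. Then $\mu$ and $p_1$ determine $\nu_1$ and the pencil $H_{234}$ of sections vanishing at $p_2,p_3,p_4$.*

*Proof.* The pencil is the orthogonal of $H^0(\mathcal I_{p_1}\otimes G)$, and the restriction of $\sigma_\mu$ to it determines $\nu_1$. ∎

**Proposition 2.2.2.** *The sum map $\Sigma:\hat X^4\to M$ is dominant, and its general fibre is irreducible.*

*Proof.* We first show that $\Sigma$ is a submersion outside a subset of codimension $2$. By Terracini's lemma, it fails to be one at a quadruple of nonzero vectors exactly when some nonzero $\ell\in H^0(L)$ is singular at $p_1,\dots,p_4$. By Lemma 2.1.3 this locus in $X^4$ does not contain $D$. In particular $\Sigma$ is dominant.

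Suppose that the locus contains an irreducible divisor $D'\ne D$. We may assume that $(p_2,p_3,p_4)$ maps $D'$ onto $X^3$. Choose an irreducible family of such pairs $((\nu_i),[\ell])$ dominating the preimage of $D'$ in $\hat X^4$. It has dimension at least $15$. The contact form $\ell(d\mu)=\sum\ell(d\nu_i)$ vanishes on it, so its image in $M\times\mathbb P(M^\vee)$ has dimension at most $13$.

Hence a general member lies on a surface along which $\mu$ and $[\ell]$ are constant. Hyperplane sections of $X$ are reduced, so their singular loci have dimension at most $1$. Our member thus lies on a curve along which $p_1$ is constant too. By Lemmas 2.2.1 and 2.1.3 i), all the $p_i$, and so all the $\nu_i$, are constant on this curve. This is absurd.

Now consider the graded ring of regular functions on $\hat X^4$ which are algebraic over $\mathbb C(M)$. Let $\varphi$ be homogeneous of degree $e>0$ in this ring, and let $\mu_a$ be linear coordinates on $M$. Then $d\varphi=\sum\varphi_a\,d\mu_a$, where the $\varphi_a$ are rational functions of degree $e-1$, algebraic over $\mathbb C(M)$. They are regular where $\Sigma$ is a submersion, hence everywhere by normality. Euler's formula $e\varphi=\sum\mu_a\varphi_a$ and induction on $e$ give $\varphi\in\mathbb C[M]$.

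A rational function on $\hat X^4$ which is algebraic over $\mathbb C(M)$ becomes integral over $\mathbb C[M]$, hence regular, after multiplication by a nonzero element of $\mathbb C[M]$. So $\mathbb C(M)$ is algebraically closed in $\mathbb C(\hat X^4)$. ∎

### 2.3. Smoothness and projectivity

Let $Y\subset\operatorname{Hilb}^4(X)$ be the open set of local complete intersections. It is smooth and irreducible of dimension $12$, and its universal subscheme is smooth. Let $I\to Y$ be the vector bundle with fibres $H^0(L|_Z)^\vee$. There is a natural map $I\to M$.

Assume that $\sigma_\mu$ is nondegenerate. Let $Z\in S_\mu$, and let $\lambda\in H^0(L|_Z)^\vee$ map to $\mu$. Then $\sigma_\mu$ is the pullback of the form $\lambda(s\wedge t)$ on $H^0(G|_Z)$. Therefore
$$H\xrightarrow{\ \sim\ }H^0(G|_Z),\qquad \lambda\text{ generates the }\mathcal O_Z\text{-module }H^0(L|_Z)^\vee. \tag{2}$$
Taking wedge products, we see that $Z$ spans a $\mathbb P^3$. Moreover $Z$ is Gorenstein of length $4$, so it lies in $Y$. Thus $S_\mu$ is the fibre of $I\to M$ over $\mu$.

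**Proposition 2.3.1.** *For general $\mu$, $S_\mu$ is a smooth irreducible projective surface.*

*Proof.* By generic smoothness $S_\mu$ is a smooth surface, and for dimension reasons reduced schemes are dense in it. It is nonempty and irreducible by Proposition 2.2.2. To see that it is closed in $\operatorname{Hilb}^4(X)$, it suffices to show that every $Z$ in its closure spans a $\mathbb P^3$.

For a finite scheme $Z$ let $r_Z:H\to H^0(G|_Z)$ be the restriction, and put
$$\tau_Z=r_Z\circ\sigma_\mu^{-1}\circ{}^tr_Z:\ H^0(G|_Z)^\vee\longrightarrow H^0(G|_Z).$$
If $Z\in S_\mu$, then $\tau_Z$ is $\mathcal O_Z$-linear by (2). This property is closed and passes to subschemes.

Suppose that $Z$ is in the closure and does not span a $\mathbb P^3$. Take $Z'\subset C$ as in Lemma 2.1.2. Let $s\in H$ be such that $r_{Z'}(s)$ is killed by a maximal ideal of $\mathcal O_{Z'}$. Each $s\wedge t$ then vanishes on a subscheme of colength one in $Z'$, hence on $C$. As $G$ is globally generated, $s|_C=0$.

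So $\ker r_{Z'}$ equals $H_C:=H^0(\mathcal I_C\otimes G)$, and $r_{Z'}(H)$ contains no nonzero submodule. Hence $\tau_{Z'}=0$. This means that $H_C^\perp\subset H_C$.

Fix $C$. Since $G|_C$ is not trivial, $b=\dim H_C^\perp\ge3$. The condition $H_C^\perp\subset H_C$ is the vanishing of $\sigma_\mu^{-1}$ on the annihilator of $H_C$. A tangent vector $\mu'$ to this locus therefore satisfies $\sigma_{\mu'}|_{H_C^\perp}=0$. By Lemma 2.1.1 the locus has codimension at least $2b-3\ge3$ in $M$. As $C$ depends on at most two parameters, a general $\mu$ avoids all these loci. ∎

### 2.4. The quadruple cover

Let $\mu$ be general and $S=S_\mu$. Let $W\subset S\times X$ be the universal subscheme, with projections $\pi:W\to S$ and $\rho:W\to X$. It is a smooth surface by generic smoothness, and it is irreducible by Proposition 2.2.2. From (2) we get
$$\pi_*\rho^*G\simeq\mathcal O_S^{\,8},\qquad \rho^*L\simeq\omega_\pi, \tag{3}$$
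and $\mu$ is the trace map on sections of $L$. The spans $\langle Z\rangle$ form a subbundle $(\pi_*\rho^*L)^\vee\simeq\pi_*\mathcal O_W$ of $M\otimes \mathcal O_S$.

Put $h=-c_1(\pi_*\mathcal O_W)\in \operatorname{Pic}S$. For a bundle $\mathcal A$ on $W$ we have $c_1(\pi_*\mathcal A)=\operatorname{Nm}(\det\mathcal A)-\operatorname{rk}(\mathcal A)\,h$. In particular $\operatorname{Nm}(\omega_\pi)=2h$.

**Theorem 2.4.1.** *$S$ is a K3 surface. The map $\rho$ is birational onto a member of $|2L|$, so $\rho(W)$ lies in no hyperplane. Moreover $K_W^2=44$ and $\chi(\mathcal O_W)=15$.*

*Proof.* Let $\mathcal N$ be the normal bundle of $W$ in $S\times X$, so that $T_Y|_S=\pi_*\mathcal N$. We have exact sequences
$$0\to T_W\to\pi^*T_S\oplus\rho^*T_X\to\mathcal N\to0,$$
$$0\to T_S\to\pi_*\mathcal N\to (M\otimes\mathcal O_S)/\pi_*\mathcal O_W\to0 .$$
The first gives $\det\mathcal N=\omega_\pi^2$, so $c_1(\pi_*\mathcal N)=4h-3h=h$. The second then shows that $\omega_S$ is trivial. Hence $K_W=\rho^*L$.

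Next we show that $\rho$ is birational onto its image. Let $(\nu_i)$ be general in $\hat X^4$, and let $\sum\nu_i=\sum\nu_i'$ with $p_1'=p_1$. By Lemma 2.2.1 we have $\nu_1'=\nu_1$, and $p_2',p_3',p_4'$ are among the finitely many common zeros of $H_{234}$. As $\nu_2+\nu_3+\nu_4$ is general in the span of $p_2,p_3,p_4$, the two triples span the same plane. They coincide by Lemma 2.1.2.

So $\rho(W)\in|mL|$ for some $m\ge1$. Write $\chi_S=\chi(\mathcal O_S)$ and $\chi_W=\chi(\mathcal O_W)$. Riemann–Roch and Noether's formula give
$$\chi(\rho^*G)=2\chi_W-7m,\qquad \chi(\rho^*T_X)=3\chi_W-24m,$$
$$\chi(\pi^*T_S)=2\chi_W-48\chi_S,\qquad \chi(T_W)=44m-10\chi_W,\qquad\chi(T_S)=-10\chi_S .$$
From (3) we get $2\chi_W=7m+8\chi_S$. From the two exact sequences we get $16\chi_W=68m+52\chi_S$. Hence $\chi_S=m>0$. So $S$ is a K3 surface, $m=2$ and $\chi_W=15$. ∎

## 3. Four planes in $\mathbb P^6$

### 3.1. A normal form

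In this section $\{i,j,k,l\}=\{1,2,3,4\}$. Choose a basis $z$, $x_{ij}$ $(i<j)$ of $V$, with dual basis $\zeta$, $\xi_{ij}$. Put $x_{ji}=-x_{ij}$, $\xi_{ji}=-\xi_{ij}$ and $y_{ij}=x_{ij}-z$. For an even permutation $(i,j,k,l)$ put
$$U_i=\langle y_{jk},y_{kl},y_{lj}\rangle,\qquad \omega_i=y_{jk}\wedge y_{kl}\wedge y_{lj}.$$
The group $\mathfrak S_4$ acts on $V$ by permuting the indices and multiplying $z$ by the sign. This action has determinant $1$ and permutes the $\omega_i$. We have $U_i\oplus U_j=\ker\xi_{ij}$, and these six hyperplanes meet in $\mathbb Cz$.

**Lemma 3.1.1.** *The quadruple $(U_i)$ has trivial stabilizer in $PGL(V)$, and its orbit is open in $G(3,V)^4$.*

*Proof.* An automorphism preserving each $U_i$ can be scaled to fix $z$. The decomposition of $-2z$ in $U_i\oplus U_j$ is $y_{kl}+y_{lk}$. So the automorphism fixes every $y_{kl}$ and is the identity. Finally both $PGL(V)$ and $G(3,V)^4$ have dimension $48$. ∎

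Let $\Gamma\subset\wedge^2V^\vee$ be the space of skew forms vanishing on every $U_i$. With $c_{ij}=\eta(x_{ij},z)$, a form $\eta$ lies in $\Gamma$ if and only if
$$\eta(x_{kj},x_{kl})=\operatorname{sgn}(i,j,k,l)\,(c_{kj}+c_{kl}) \tag{4}$$
for all permutations $(i,j,k,l)$. So $\dim\Gamma=9$, with the six $c_{ij}$ and the three $\eta(x_{ij},x_{kl})$ as coordinates.

**Lemma 3.1.2.** *A general net with four general points of its threefold $X$ is equivalent under $PGL(V)$ to a general net $N\subset\Gamma$ with the points $U_1,\dots,U_4$. The resulting rational map $[z]:X^4\dashrightarrow\mathbb P(V)$ is not constant.*

*Proof.* Let $(j,k,l)$ run over the cyclic permutations of $(2,3,4)$. Define $\eta_1,\eta_2,\eta_3\in\Gamma$ by their nonzero coordinates:
$$\eta_1(x_{kl},x_{1j})=1,\qquad \eta_2(x_{kl},x_{1j})=j,\qquad \eta_3(x_{kl},z)=1 .$$
Let $w=w_0z+\sum w_jx_{1j}$. By (4), the values of the three forms on $(y_{kl},w)$ are $w_j$, $jw_j$ and $w_0-w_k+w_l$.

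A tangent vector to $G(3,V)$ at $U_1$ sends $y_{kl}$ to such a vector $w^j$. It preserves isotropy for $\eta$ when $\eta(y_{kl},w^k)=\eta(y_{lj},w^j)$. For $\eta_1$ and $\eta_2$ together this says that $w^j=a_jz+d_jx_{1j}$. For $\eta_3$ it then says that $a_k-a_j=d_j+d_k$.

The solutions form a space of dimension $3$, and some have $d_2\ne0$. Along such a vector $z$ leaves $U_1+U_2$ to first order, because $-2z=y_{34}+y_{43}$ and $\xi_{12}(w^2)=d_2$.

Both properties persist for a general $N\subset \Gamma$. By symmetry, the nine equations of its isotropic locus are then transversal at all four points $U_i$. So these points follow any small deformation of $N$ in $G(3,\wedge^2V^\vee)$, and we conclude by Lemma 3.1.1. ∎

### 3.2. A Segre threefold

Let $A$ be the $3$-dimensional space with generators $\delta_1,\dots,\delta_4$ of sum zero. Let $B$ be the $2$-dimensional space with generators $\delta_P$ of sum zero, indexed by the three partitions $P=ij|kl$. We identify $A\otimes B$ with the hyperplane $\ker\zeta$ by
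$$\delta_j\otimes\delta_{ij|kl}=x_{ik}+x_{il}.$$
This formula respects the relations. It maps $\delta_j\otimes B$ onto $U_j\cap\ker\zeta$, and these four subspaces span $\ker\zeta$. So it is an $\mathfrak S_4$-equivariant isomorphism.

**Proposition 3.2.1.**

i) *Every $\eta\in\Gamma$ vanishes on $a\otimes B$ for all $a\in A$.*

ii) *For a general net $N\subset\Gamma$, the only points of $X$ containing a subspace $a\otimes B$ with $a\neq0$ are $U_1,\dots,U_4$.*

*Proof.* i) The quadratic form $a\mapsto\eta(a\otimes\delta_{13|24},a\otimes\delta_{14|23})$ vanishes at each $\delta_i$. By (4), its value at $\delta_1+\delta_2$ is
$$\eta(x_{32}+x_{41},x_{42}+x_{31})=-(c_{23}+c_{24})-(c_{32}+c_{31})-(c_{41}+c_{42})-(c_{14}+c_{13})=0.$$
By symmetry it vanishes at every $\delta_i+\delta_j$, so it is zero.

ii) By i), restriction to $A\otimes B$ maps $\Gamma$ to $(\wedge^2A\otimes S^2B)^\vee$. This map is injective by (4), hence bijective. For general $N$ the induced pairing between $N\otimes B$ and $\wedge^2A\otimes B$ is perfect. Indeed it is so for $N=\wedge^2A^\vee\otimes\beta$, with $\beta\in S^2B^\vee$ nondegenerate.

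Hence there is a linear map $\psi:A\to\wedge^2A\otimes B$ with the following property: for $w\in A\otimes B$, the space $(a\otimes B)\oplus\mathbb C(tz+w)$ is isotropic for $N$ if and only if $a\wedge w=t\,\psi(a)$.

If $t=0$ then $w\in a\otimes B$, which is excluded. So an isotropic space of this form is determined by $[a]$, and $a\wedge\psi(a)=0$ in $\wedge^3A\otimes B$.

Write $U_i=(\delta_i\otimes B)\oplus\mathbb C(z+w_i)$. Then $\psi(\delta_i)=\delta_i\wedge w_i$, so $a\mapsto a\wedge\psi(a)$ is $\mathfrak S_4$-equivariant up to the sign character. Its value at $\delta_1+\delta_2$ is $\delta_1\wedge\delta_2\wedge(w_2-w_1)$, which is nonzero because $U_1\cap U_2=0$. Since $B$ is an irreducible representation, the two components of this map are independent conics through the four points $[\delta_i]$. They have no other common zero. ∎

### 3.3. The quadratic form of a trivector

Fix an isomorphism $\wedge^7V\simeq\mathbb C$. A trivector $\mu$ defines a symmetric map $q:V^\vee\to V$ by
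$$q(\xi,\xi')=\iota_\xi\mu\wedge\iota_{\xi'}\mu\wedge\mu .$$
It is invertible for general $\mu$ [Hit]. Sums of three decomposable trivectors fill a hypersurface (Schouten; see [AOP]), so a general trivector is a sum of four. By Lemma 3.1.1, $q$ is therefore invertible for $\mu=\sum\nu_i$, with $\nu_i=\lambda_i\omega_i$ and general $\lambda_i$.

Define $t_{ij}\in V^\vee$ by $t_{ij}(v)=v\wedge\nu_i\wedge\nu_j$. For $e\in\mathbb C^4$ with $\sum e_i=0$ and $P=ij|kl$, put
$$\phi_P(e)=(e_i-e_j)t_{ij}+(e_k-e_l)t_{kl}-(e_i+e_j)(t_{ik}+t_{il}+t_{jk}+t_{jl}). \tag{5}$$
This depends only on $P$ and $e$, and $\sum_P\phi_P(e)=0$.

**Proposition 3.3.1.** *For general $\lambda_i$ there is $\kappa\neq0$ such that, for all $e$ and $P$,*
$$q(\phi_P(e))=2\kappa\Big(\sum_i\lambda_ie_i\delta_i\Big)\otimes\delta_P .$$

*Proof.* In the expansion of $q$, a term involving the same $\omega_i$ twice is zero. So $q=\lambda_1\lambda_2\lambda_3\lambda_4\sum q_i/\lambda_i$, where $q_i$ is the form of $\omega_j+\omega_k+\omega_l$.

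We have $q_i(\xi_{jk},\cdot)=0$, because all the factors of each term lie in $\wedge^\bullet\ker\xi_{jk}$. In the same way $q_i(\xi_{ij},\xi_{ij})=0$. The transposition $(kl)$ gives $q_i(\xi_{ij},\zeta)=0$. By symmetry $q_i(\xi_{ij})=c\,(x_{ik}+x_{il})$, with $c$ independent of $i$ and $j$.

Also $t_{ij}$ is a fixed nonzero multiple of $\lambda_i\lambda_j\xi_{ij}$. With $d_i=\lambda_i\delta_i$ we obtain
$$q(t_{ij})=\kappa\,(d_i-d_j)\otimes\delta_{ij|kl},$$
where $\kappa\ne0$ since $q$ is invertible. As the three $\delta_P$ add up to zero,
$$q(t_{ik}+t_{il}+t_{jk}+t_{jl})=-\kappa\,(d_i+d_j-d_k-d_l)\otimes\delta_{ij|kl}.$$
Substituting in (5) gives the formula. ∎

## 4. Two rigid bundles on $S$

### 4.1. The bundles of the cover

Put
$$E=\ker(\pi_*\omega_\pi\xrightarrow{\operatorname{tr}}\mathcal O_S),\qquad F=\ker(S^2E\to\pi_*\omega_\pi^2).$$
Then $\pi_*\mathcal O_W=\mathcal O_S\oplus E^\vee$. By the structure theorem of Casnati and Ekedahl for Gorenstein covers of degree $4$ [CE], the map defining $F$ is surjective, $F$ has rank $2$, and $c_1(F)=c_1(E)=h$.

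Theorem 2.4.1 gives $\chi(E)=13$, hence $\mathrm{ch}_2(E)=7$ and $\chi(S^2E)=47+h^2/2$. It also gives $\chi(\omega_W^2)=59$. We write $v=(r,c,s)$ for the Mukai vector of a sheaf with rank $r$, first Chern class $ch$ and $\chi=r+s$. Thus
$$v(E)=(3,1,10),\qquad v(F)=(2,1,\tfrac{h^2}{2}-14),\qquad c_2(F)=16. \tag{6}$$

Let $Z=\{p_1,\dots,p_4\}\in S$ be reduced, with $\mu=\sum\nu_i$. The trace trivializes $\omega_\pi$ over $Z$, so $E_Z=\{e\in\mathbb C^4:\sum e_i=0\}$. For $P=ij|kl$ let $\gamma_P\in E_Z$ have entries $1$ at $i,j$ and $-1$ at $k,l$. Then
$$F_Z=\Big\{\sum f_P\gamma_P^2\ :\ \sum f_P=0\Big\},\qquad F_Z^\vee=B .$$
Formula (5) defines a map $\Phi_Z:V\to\operatorname{Hom}(E_Z,F_Z)$, independent of the numbering, by
$$\Phi_Z(v)(e)=\sum_P\phi_P(e)(v)\,\gamma_P^2 .$$

**Proposition 4.1.1.** *The maps $\Phi_Z$ come from a linear map $\Phi:V\to\operatorname{Hom}(E,F)$. For general $Z$, written in normal form, the composition*
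$$q\circ{}^t\Phi_Z:\ E_Z\otimes F_Z^\vee\longrightarrow A\otimes B\subset V$$
*is the tensor product of an isomorphism $E_Z\to A$ with the identity of $B$. In particular $\Phi_Z$ is surjective, with kernel $\mathbb Cz$.*

*Proof.* The assertions on $\Phi_Z$ follow from Proposition 3.3.1, since $e\mapsto\sum\lambda_ie_i\delta_i$ is bijective when $\sum1/\lambda_i\ne0$.

It remains to extend $\Phi$ across the branch curve, and we may ignore finitely many points. So consider a point of $S$ where $Z$ has one double point and two simple points. Let $\epsilon^2$ be a local equation of the branch curve, with $\epsilon\mapsto-\epsilon$ exchanging the sheets $1$ and $2$. Then $E$ has the local basis
$$u_1=(1,1,-1,-1),\qquad u_2=(0,0,1,-1),\qquad u_3=\epsilon^{-1}(1,-1,0,0),$$
and $F$ has the local basis $u_1^2-u_2^2-\epsilon^2u_3^2$, $\,u_2u_3$. The coordinates $(f_{12|34},f_{13|24},f_{14|23})$ of these two sections are $(1,-\frac12,-\frac12)$ and $\frac1{4\epsilon}(0,1,-1)$. By parity in $\epsilon$, a rational section of $F$ is regular as soon as its coordinates have at most simple poles in $\epsilon$.

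Now $\nu_1$ and $\nu_2$ have at most simple poles, while $\nu_1+\nu_2$, $\nu_3$ and $\nu_4$ are regular. The subspaces $p_1$ and $p_2$ of $V$ agree at $\epsilon=0$, so $\epsilon\nu_1\wedge\epsilon\nu_2$ is divisible by $\epsilon^3$. Hence $t_{12}$ is regular and every $t_{ij}$ has at most a simple pole. This settles the images of $u_1$ and $u_2$. For $e=\epsilon u_3$ the three forms (5) are
$$2t_{12},\qquad -t_{12}\pm\big((t_{13}+t_{23})-(t_{14}+t_{24})-t_{34}\big),$$
and they are regular. ∎

### 4.2. Stability on the generic fibre

We do not yet know that a very general $S_\mu$ has Picard rank one. So we fix a general $X$, put $K=\mathbb C(M)$, and work on the generic fibre $S_K$ of $I\to M$. All the previous constructions are defined over $K$.

**Lemma 4.2.1.** $\operatorname{Pic}(S_K)=\mathbb Zh$, *and $h$ is ample.*

*Proof.* The locus of reduced schemes in $Y$ is the free quotient by $\mathfrak S_4$ of $X^4$ minus its diagonals, which have codimension $3$. So its Picard group is generated by $\operatorname{Nm}(L)$ and the sign character. The latter is $\det\pi_*\mathcal O$ for the universal subscheme. The complement of this locus is an irreducible divisor of class $-2c_1(\pi_*\mathcal O)$.

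Thus $\operatorname{Nm}(L)$ and $h$ generate $\operatorname{Pic}Y=\operatorname{Pic}I$, and hence $\operatorname{Pic}S_K$. On $S_K$ we have $\operatorname{Nm}(L)=2h$. As $S_K$ is projective and $2h$ is effective, $h$ is ample. ∎

Call a torsion-free sheaf on $S_K$ *$K$-stable* if it is slope stable with respect to subsheaves defined over $K$. We use $c/r$ as the slope. The next lemma is Mukai's inequality [Muk87] in this setting.

**Lemma 4.2.2.** *Let $\mathcal A$ be $K$-stable with $v(\mathcal A)=(r,c,s)$. Over $\bar K$ the bundle $\mathcal A^{\vee\vee}$ is a direct sum of Galois conjugate stable bundles. Their number $n$ divides $r$, $c\,h^2$ and $\chi(\mathcal A^{\vee\vee})$, and*
$$2rs\le c^2h^2+2n^2 .$$

*Proof.* Passing to the double dual can only increase $s$, so assume that $\mathcal A$ is locally free. The Harder–Narasimhan filtration of $\mathcal A_{\bar K}$, and then its socle, descend to $K$. Hence $\mathcal A_{\bar K}$ is polystable. The sum of a Galois orbit of isotypic components also descends, so all the summands are conjugate. Finally $2rs-c^2h^2=\chi(\mathcal A,\mathcal A)\le2\dim\operatorname{End}\mathcal A\le2n^2$. ∎

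### 4.3. The degree of $S$

**Theorem 4.3.1.** *We have $h^2=58$, so $h$ is primitive. The bundles $E$ and $F$ are stable over $\bar K$, with Mukai vectors $(3,1,10)$ and $(2,1,15)$. The map $\Phi$ is an isomorphism.*

*Proof.* The bundle $E$ is generated by the hyperplane $\ker\mu\subset H^0(L)$, and $H^0(E^\vee)=0$ because $W$ is connected. So every nonzero torsion-free quotient of $E$ has $c\ge1$, and $E$ is $K$-stable. In Lemma 4.2.2 the integer $n$ divides $3$ and $13$. Hence $E$ is stable over $\bar K$, and $h^2\ge58$.

The bundle $S^2E$ is semistable of slope $2/3$. So line bundles in $F$ have $c\le0$, and $F$ is $K$-stable. If $F$ is stable over $\bar K$, then (6) and Lemma 4.2.2 give $h^2\le58$. Otherwise $F_{\bar K}=F_1\oplus F_2$, with $h^2\le64$ and $\chi(F)$ even, so that $h^2\in\{60,64\}$.

Before excluding these two cases we compute $\operatorname{Hom}(E,F)$. As in [Yos, Lemma 2.1], a nonsplit extension of $F$ by $E$ is $K$-stable. Indeed, $5c-2r$ is negative on nonzero subsheaves of $E$, and at most $1$ on subsheaves of $F$, with equality only for $(r,c)=(2,1)$. So a saturated destabilizing subsheaf would map isomorphically to $F$.

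Such an extension has Mukai vector $(5,2,\frac{h^2}2-4)$. Here $n=1$, as $n$ divides $5$, $2h^2$ and $\frac{h^2}2+1$. Lemma 4.2.2 would then give $h^2\le42$. So $\operatorname{Ext}^1(F,E)=0$. Also $\operatorname{Hom}(F,E)=0$ by stability. Serre duality and Riemann–Roch give
$$\dim\operatorname{Hom}(E,F)=\tfrac{h^2}2-22. \tag{7}$$

Suppose that $h^2=64$. Then $c_1(F_1)-c_1(F_2)$ is orthogonal to $h$ and has square $h^2-4c_2(F)=0$. So $F_1\simeq F_2$, and $\operatorname{End}F$ is a division algebra of dimension $4$ over $K$. It cannot act on the $10$-dimensional space $\operatorname{Hom}(E,F)$.

Suppose that $h^2=60$. Then $\operatorname{Hom}(E,F_1)$ has dimension $4$. So the spaces $q\,{}^t\Phi_Z(E_Z\otimes F_{1,Z}^\vee)$ lie in a fixed $4$-dimensional subspace $V'\subset V\otimes\bar K$. By Proposition 4.1.1 they have the form $A\otimes b$ with $b\neq0$, so they meet each $U_i$. Hence the wedge product of the three equations of $V'$ vanishes on $\rho(W)$. It is a nonzero section of $L$ by Lemma 2.1.1, and this contradicts Theorem 2.4.1.

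Thus $h^2=58$, $F$ is stable, and $\dim\operatorname{Hom}(E,F)=7$ by (7). Suppose finally that $\Phi$ has a kernel. By Proposition 4.1.1, the point $[z]$ is then constant on the general $S_\mu$. So $[z]:\hat X^4\dashrightarrow\mathbb P(V)$ factors as $\bar z\circ\Sigma$.

Since $[z]$ is unchanged when one $\nu_i$ is rescaled, the differential of $\bar z$ at $\mu$ kills $\langle Z\rangle$ for general $Z\in S_\mu$. These spaces span $M$ by Theorem 2.4.1. So $[z]$ is constant, which contradicts Lemma 3.1.2. ∎

### 4.4. A net of skew forms defined by $(S,h)$

Put $R=\operatorname{Hom}(E,F)$. Two elements $\alpha,\beta\in R$ define the quadratic form $e\mapsto\alpha(e)\wedge\beta(e)$ on $E$. Let
$$N_S=\ker\big(\wedge^2R\to H^0(S^2E^\vee(h))\big).$$
This is the space of skew forms on $R^\vee$ which vanish on the image of $e\otimes F_Z^\vee$ for all $Z\in S$ and $e\in E_Z$.

**Proposition 4.4.1.** *The space $N_S$ has dimension $3$.*

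*Proof.* Put $E'=E^\vee(h)$, with Mukai vector $(3,2,39)$. Since $F\simeq F^\vee(h)$, we have $R=\operatorname{Hom}(F,E')$. The evaluation map $R\otimes F\to E'$ is generically surjective by Proposition 4.1.1. Its image has slope at least $1/2$, so its cokernel has finite length $u$. Its kernel $T$ is locally free, with $v(T)=(11,5,66+u)$.

As $\operatorname{Hom}(F,T)=0$, every nonzero subsheaf of $T$ has $r-2c\ge1$. Its slope is thus less than $5/11$ if $r<11$, and $T$ is $K$-stable. Lemma 4.2.2 applies with $n=1$ and gives $u=0$. We obtain an exact sequence
$$0\to T\to R\otimes F\to E'\to0. \tag{8}$$

We claim that $\operatorname{Ext}^1(T,E)=0$. An extension of $T$ by $E$ has Mukai vector $(14,6,76)$. Filter it with $K$-stable factors of nonincreasing slopes. These slopes are at most $5/11$, so each factor has $r-2c\ge1$, and there are at most two factors.

With one factor we have $n\le2$, and Lemma 4.2.2 gives $s\le74$, which is false. With two factors, each has $r=2c+1$ and $n=1$, hence $s\le(29c^2+1)/(2c+1)$. Their values of $c$ are $(3,3)$, $(4,2)$ or $(5,1)$. The first two cases give $76\le37+37$ and $76\le51+23$, which are false. In the last case the first factor has slope $5/11$, so it has no nonzero map to $E$. It therefore maps isomorphically to $T$, and the extension splits. This proves the claim.

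Also $\operatorname{Hom}(T,E)=0$ by stability, so Serre duality gives $\operatorname{Ext}^i(E,T)=0$ for $i=1,2$. By (8), the map $R\otimes R\to H^0(E^\vee\otimes E^\vee(h))$ is surjective and $E^\vee\otimes E^\vee(h)$ has no higher cohomology. Hence $\wedge^2R$, of dimension $21$, surjects onto a space of dimension
$$\chi(S^2E^\vee(h))=12+64-232+174=18 .\qquad∎$$

Theorem 4.3.1 and Proposition 4.4.1 state constructible properties of the geometric generic fibre. So they hold for the complex surface $S_\mu$ of a general pair $(N,\mu)$.

## 5. The moduli space

### 5.1. Rationality

Let $\mathcal P$ be a birational quotient by $PGL(V)$ of the space of pairs $(N,[\mu])$, with $[\mu]\in\mathbb P(M)$. Its dimension is $6+13=19$.

**Theorem 5.1.1.** *The map $\mathcal P\dashrightarrow\mathcal F_{30}$, $(N,[\mu])\mapsto(S_\mu,h)$, is birational, and $\mathcal F_{30}$ is rational.*

*Proof.* Both spaces are irreducible of dimension $19$. So it is enough to recover a general pair from its surface $(S,h)$.

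The Mukai vectors of $E$ and $F$ have square $-2$. A stable bundle with such a vector is unique up to isomorphism [Muk87]. Hence $(S,h)$ determines the following data:

- the space $R^\vee$, the net $N_S$, and its isotropic locus $X_S\subset G(3,R^\vee)$;
- for a general point $Z\in S$, the set of points of $X_S$ which contain the image of $e\otimes F_Z^\vee$ for some $e\ne0$.

Consider the isomorphism $q\circ{}^t\Phi:R^\vee\to V$. By Proposition 4.1.1 it carries the subspaces $e\otimes F_Z^\vee$ to the subspaces $a\otimes B$. By Proposition 3.2.1 i), the pullback of $N$ lies in $N_S$, and they are equal by Proposition 4.4.1. So this isomorphism identifies $X_S$ with $X$.

By Proposition 3.2.1 ii), it identifies the above set with the four points of the scheme $Z\subset X$. We have thus recovered the subbundle of $M\otimes\mathcal O_S$ with fibres $\langle Z\rangle$. It is isomorphic to $\pi_*\mathcal O_W$ and $W$ is connected, so its space of sections is $\mathbb C\mu$. This proves birationality.

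The spaces $M\otimes(\det N)^{4}$ form a $PGL(V)$-linearized vector bundle over an open set of nets on which the action is free. This bundle descends to the quotient. So $\mathcal P$ is birational to $\mathcal M_3\times\mathbb P^{13}$, and $\mathcal M_3$ is rational by Katsylo's theorem [Kat]. ∎

**Corollary 5.1.2.** *The universal surface $\mathcal F_{30,1}$ is rational.*

*Proof.* By the theorem it is birational to the space of triples $(N,[\mu],Z)$ with $Z\in S_\mu$, modulo $PGL(V)$. By Lemmas 3.1.1 and 3.1.2 this space is birational to
$$\big(G(3,\Gamma)\times\mathbb P\langle\omega_1,\dots,\omega_4\rangle\big)/\mathfrak S_4 .$$
The group $\mathfrak S_4$ acts linearly on $\Gamma$, and generically freely on the second factor with quotient $\mathbb P(1,2,3,4)$. So the space is birational to $G(3,9)\times\mathbb P(1,2,3,4)$. ∎

### 5.2. A relation with genus ten

**Remark 5.2.1.** A general trivector $\mu$ has stabilizer $G_2$ in $PGL(V)$, and the skew forms whose contraction with $\mu$ vanishes make up the adjoint representation $\mathfrak g_2$. Fixing $\mu$ instead of $N$ in Theorem 5.1.1 shows that $\mathcal F_{30}$ is birational to $G(3,\mathfrak g_2)/G_2$. This quotient is also Mukai's parameter space for K3 surfaces of genus $10$ [Muk88]. We do not know a direct geometric relation between the two K3 surfaces attached to a net in $\mathfrak g_2$.
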